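\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\A}{\mathbf A}
\newcommand{\T}{\mathbf T}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\rb}{\bar\rho}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mp}{Mp}
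\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Quadratic twists with minimal $p$-Selmer group beyond the square root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E/\Q$ be an elliptic curve and $p\geq5$ any prime for which the Galois representation on $E[p]$ is surjective. By studying an integral theta lift in Taylor--Wiles families we show that $\gg X^{2/3}/\log X$ integers $|d|\le X$ give a twist $E_d$ with trivial $p$-Selmer group, and that the same bound holds for squarefree $d$ along an unbounded sequence of $X$. We prove the same for $p$-Selmer rank one, and allow arbitrary local conditions on $d$ compatible with the root number. The previous exponent, obtained for all sufficiently large $p$, was $1/2$.
\end{abstract}

\section{Introduction}
The central values of the quadratic twists $E_d$ of an elliptic curve $E/\Q$ are governed by modular forms of weight $3/2$. Ono and Skinner \cite{OS} and Bruinier \cite{Bru} studied such forms modulo a prime $p$. Kohnen and Ono \cite{KO} and James and Ono \cite{JO} showed that, for $p$ sufficiently large in terms of $E$, there are $\gg X^{1/2}/\log X$ twists with $|d|\le X$ and trivial $p$-Selmer group. These arguments start from a coefficient already known to be a unit. The existence of such a twist for a \emph{given} $p$ is a question of Kolyvagin, which was refined and studied by Prasanna \cite{Pra}. We refer to \cite{BH} for recent work on curves with a point of order $p$. A proof of Goldfeld's conjecture has been announced in \cite{OA1}; it determines the rank of almost all twists, but not their $p$-Selmer groups for odd $p$.

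In this paper we go past the exponent $1/2$, for every $p\ge5$ such that $G_\Q\to{\rm Aut}(E[p])$ is onto. There is no hypothesis on the reduction of $E$ at $p$ or on Tamagawa numbers. Prescribe the square class of $d$ at finitely many places. We prove in Theorem \ref{main} that among such integers $d$
\begin{equation}\label{intro}
\#\{|d|\le X:\ \dim\Sel_p(E_d)\le1\}\gg X^{2/3}/\log X
\end{equation}
for all large $X$. The dimension is then $0$ or $1$ according as the root number is $+1$ or $-1$. (A single twist accounts for only $O(X^{1/2})$ of these integers.) For squarefree $d$ we obtain \eqref{intro} for some $X$ in every interval $[Y,Y^4]$ with $Y$ large. We do not prove it for all $X$ in that case, where our bound is $X^{1/2}/\log X$, and the expected positive proportion remains open.

In Section \ref{stheta} we set up the theta lift of a definite ternary quadratic space, as in Gross \cite{Gro}. Its Fourier coefficients are periods over integral special divisors; this is the zero-dimensional case of the theory of Kudla and Millson \cite{KM}. In Section \ref{count} we count the non-zero coefficients of an eigenform modulo $p$. Kohnen and Ono find one such coefficient for each auxiliary prime $\ell$, with index a multiple of $\ell$. We find $\gg\ell$ of them, because splitting the multiples of $\ell$ into classes modulo $\ell^2$ does not lead out of level $\Gamma(\ell)$. For general lower bounds on the number of non-zero coefficients see \cite{BGS}. Bounds for sums of least exponents in residue classes, modulo powers of $2$, are used in \cite{Par}.

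It remains to find an eigenform modulo $p$ whose non-zero coefficients force the Selmer group to be small. We show in Section \ref{relations} that the special divisors satisfy relations which persist at all Taylor--Wiles levels. In Section \ref{deform} we prove that Selmer classes of different twists deform along transversal loci of a Taylor--Wiles family. By a version of the reciprocity law of Bertolini and Darmon \cite{BD} the corresponding periods vanish on these loci (Section \ref{reciprocity}). Too many Selmer classes would therefore make one fixed Heegner point divisible by too high a power of $p$. No Iwasawa main conjecture is needed for \eqref{intro}.

\section{Notation and terminology}

\subsection{Elliptic curves}
Let $E/\Q$ have conductor $N_E$, root number $w(E)$ and Frobenius traces $a_v$. Fix $p\ge5$ and a basis of $T_pE$, and assume that the reduction $\rb$ of $\rho_E:G_\Q\to\GL_2(\Z_p)$ is surjective. As $\SL_2(\F_p)$ is perfect, it lies in $\rb(G_M)$ for every abelian extension $M/\Q$. Write $\kappa$ for the cyclotomic character, $\ad$ for the irreducible module of trace zero endomorphisms of $\rb$, and $\chi_K$ for the character of a quadratic field $K$. By the $p$-parity theorem \cite{DD} and the Cassels--Tate pairing,
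\begin{equation}\label{parity}
(-1)^{\dim\Sel_p(E_d)}=w(E_d).
\end{equation}

Let $S$ be a finite set of primes containing those dividing $2pN_E$. By \cite[Theorem B]{FH}, every family of twists defined by square classes at finitely many places has infinitely many members of analytic rank at most one. \emph{Until Theorem \ref{main} we assume that $E$ itself has analytic rank at most one.} Put $\epsilon=-w(E)$. This is the root number of $E_{-n}$ whenever $n>0$ and all primes of $S$ split in $\Q(\sqrt{-n})$. Fix such a field $K_0=\Q(\sqrt{-n_0})$, with $n_0>3$ squarefree, for which $L(E/K_0,s)$ has a simple zero at $s=1$.

A \emph{coefficient ring} is a finite local ring $B$ with residue field $\F_p$. A \emph{lift} is a representation $G_\Q\to\GL_2(B)$ with reduction $\rb$ and determinant $\kappa$.

\begin{lem}\label{cheb}
Let $\rho$ be a lift over $B$, let $K$ be a quadratic field in which $p$ splits, and let $\chi\in\{1,\chi_K\}$. Suppose $s\in H^1(\Q,\rho\chi)$ has non-zero reduction $\bar s$. Then there are infinitely many primes $\ell\equiv2\bmod p$, inert in $K$, such that $\rho\chi(\Fr_\ell)$ has eigenvalues $1,\ell$ and $s$ generates $H^1_{\rm ur}(\Q_\ell,\rho\chi)\cong B$.
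\end{lem}

\begin{proof}
Let $L$ be the field cut out by $\rho$ and $\chi_K$. Take $z\in G_K$ with $\rb(z)=-1$. After raising $z$ to a power of $p$ we have $\rho(z)=-1$. Then $z$ is central in $\Gal(L/\Q)$, so $H^1(L/\Q,\rb\chi)=0$ and $\bar s$ maps $G_L$ onto $\rb\chi$. Since $K\not\subset\Q(E[p])$ there is $\sigma\notin G_K$ with $\rb\chi(\sigma)=\diag(1,2)$, and we may assume that it has order prime to $p$ on $L$. Then $\rho\chi(\sigma)$ has eigenvalues $1,\kappa(\sigma)$. Multiplying $\sigma$ by an element of $G_L$ we arrange that $\bar s(\sigma)\notin(\sigma-1)\rb\chi$. Now apply Chebotarev's theorem.
\end{proof}

In particular a locally trivial class in $H^1(\Q,\rb\chi)$ is zero. By Poitou--Tate duality the same holds for $H^2(\Q,\rb\chi)$.

\subsection{Local deformation rings}
For $v\in S$ let $\U_v\subset\PGL_2(\Z_v)$ be the principal congruence subgroup of level $vN_E$. Note that $\U_p$ is torsion-free. For $v\in S$, $v\ne p$, let $R_v$ be the maximal reduced $p$-torsion-free quotient of the framed deformation ring of $\rb|_{G_{\Q_v}}$ with determinant $\kappa$. Fix a finite extension of $\Q_p$ over which the Galois representations of all weight two forms with a $\U_p$-fixed vector become semistable. Define $R_p$ in the same way, using deformations with Hodge--Tate weights $0,1$ which are semistable over this extension.

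The ring $R_v$ is equidimensional, of dimension $4$ for $v\neq p$ and $5$ for $v=p$ (\cite{K1}, \cite{BG}). The representation $\rho_E$ defines $\lambda_v:R_v\to\Z_p$. Its Weil--Deligne representations are pure, hence generic, so the localization of $R_v$ at $\ker\lambda_v$ is regular \cite[\S1.2]{All}.

\begin{lem}\label{slice}
There is a sequence $\underline t_v$ of $\dim R_v-1$ elements of $\ker\lambda_v$ such that $R_v/(\underline t_v)$ is finite over $\Z_p$ and contains an element $e_v$ with $e_v\ker\lambda_v=0$ and $\lambda_v(e_v)\ne0$.
\end{lem}

\begin{proof}
The maximal ideal is the only prime containing both $p$ and $\ker\lambda_v$. By prime avoidance we can therefore choose $t_1,t_2,\ldots\in\ker\lambda_v$ which form a basis of the cotangent space at $\ker\lambda_v$, with $t_i$ outside the minimal primes of $(p,t_1,\dots,t_{i-1})$. Then $R_v/(p,\underline t_v)$ is finite, and the ideal $\ker\lambda_v$ of $R_v/(\underline t_v)$ vanishes after localization at itself.
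\end{proof}

We scale the $e_v$ so that $\prod_v\lambda_v(e_v)=p^{c_1}$. Let $p^{c_2}$ annihilate the torsion of $H^1(\Q_v,\rho_E)$ for all $v\in S$.

\subsection{Quaternion algebras}\label{quat}
Let $\mathcal E/\overline\Q$ be an elliptic curve with endomorphism ring $\mathcal O=\mathcal O_{K_0}$, and let $\mathcal O/\mathfrak n\cong\Z/N_E$. Fix $\pi:X_0(N_E)\to E$ with $\pi(\infty)=0$. The trace $y\in E(K_0)$ of $\pi(\mathcal E,\mathcal E[\mathfrak n])$ has infinite order \cite{GZ}, and complex conjugation acts on it by $\epsilon$ modulo torsion.

Bases of the Tate modules of $\mathcal E$ give embeddings $K_0\subset M_2(\Q_v)$. Let $\mathcal O_\U^*\subset\hat{\mathcal O}^*$ be the group of units with image in $\U_v$ for all $v\in S$, and let $\mu$ be the order of the kernel of
$$\A_{K_0,f}^*/K_0^*\A_f^*\mathcal O_\U^*\to{\rm Pic}(\mathcal O).$$
Write $\mu y=p^{c_3}y'$ in $E(K_0)\otimes\Z_p$, with $y'$ not divisible by $p$, and put
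$$k=c_1+c_2+c_3+2.$$
Apply Lemma \ref{cheb} to $E[p^k]$ and the Kummer class of $y'$. We obtain a prime $\ell_0\equiv2\bmod p$ outside $S$ and inert in $K_0$, such that $\Fr_{\ell_0}$ has eigenvalues $\epsilon,\epsilon\ell_0$ on $E[p^k]$ and $y'$ generates $E(\F_{\ell_0^2})/p^k\cong\Z/p^k$. Put $\Sigma=S\cup\{\ell_0\}$.

The reduction $\bar{\mathcal E}$ at a prime above $\ell_0$ is supersingular. Its endomorphism algebra $\mathbf B\supset K_0$ is the definite quaternion algebra of discriminant $\ell_0$, and our bases identify $\mathbf B_v$ with $M_2(\Q_v)$ for $v\neq\ell_0$. Put $G=\mathbf B^*/\Q^*$, viewed as an algebraic group. Let $\U_{\ell_0}$ be the image of the units of the maximal order, let $\U_v=\PGL_2(\Z_v)$ for $v\notin\Sigma$, and put $\U=\prod\U_v$. The group $G(\Q)$ acts freely on $G(\A_f)/\U$.

Deuring's correspondence, with base point $(\bar{\mathcal E},\bar{\mathcal E}[\mathfrak n])$, maps $G(\Q)\backslash G(\A_f)/\U$ Hecke-equivariantly to the supersingular points in $X_0(N_E)(\F_{\ell_0^2})$. Composing with $\pi$ we get a function
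$$f:G(\Q)\backslash G(\A_f)/\U\to\Z/p^k,\qquad T_vf=a_vf\quad(v\notin\Sigma).$$
The set $\A_{K_0,f}^*/K_0^*\A_f^*\mathcal O_\U^*$ covers the conjugates of the Heegner point $\mu$ times, so
\begin{equation}\label{heegner}
\sum_{t\in\A_{K_0,f}^*/K_0^*\A_f^*\mathcal O_\U^*}f(t)\in p^{c_3}(\Z/p^k)^*.
\end{equation}

\section{Theta lift}\label{stheta}

\subsection{Definition of special divisors}
Let $V$ be the space of trace zero elements of $\mathbf B$, with the reduced norm $N$. Put $x_0=\sqrt{-n_0}\in V$. For $v\notin\Sigma$ let $L_v\subset V(\Q_v)$ be the self-dual lattice of integral matrices.

\begin{defn}
A \emph{Taylor--Wiles set} is a finite set $Q$ of primes $q\equiv1\bmod4p$, outside $\Sigma$ and split in $K_0$, such that $\rb(\Fr_q)$ has eigenvalues $2$ and $1/2$.
\end{defn}

For $q\in Q$ let $\Xi_q$ be the prime-to-$p$ part of $\F_q^*$. Define $\U_Q\subset\U$ by requiring that the component $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ at each $q\in Q$ has $c\equiv0$ and $a/d\in\Xi_q$ modulo $q$. Put $X_Q=G(\Q)\backslash G(\A_f)/\U_Q$. Let $U_q$ and $\langle\delta\rangle$ be the double coset operators of $\diag(1,q)$ and $\diag(1,\delta)$, for $\delta\in\Z_q^*$. Together with the $T_v$ for $v\notin\Sigma\cup Q$ they generate a commutative ring $\T$ of operators on functions $\Phi$ on $X_Q$. It acts on $\Z[X_Q]$ by $\Phi(tZ)=(t\Phi)(Z)$. Put
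$$\m=(p,\ T_v-a_v,\ U_q-2,\ \langle\delta\rangle-1),\qquad M_Q=\Z_p[X_Q]_\m,$$
and let $\T_\m$ be the completion of $\T$.

We define a $\U_Q$-invariant Schwartz function $\varphi=\prod\varphi_v$ on $V(\A_f)$ as follows. For $v\in\Sigma$ take the characteristic function of a $\U_v$-stable compact open neighbourhood of $x_0$ on which $N(x)\in n_0\Z_v^{*2}$, and which meets the quadric $N(x)=n_0$ exactly in the $\U_v$-orbit of $x_0$. For $q\in Q$ take the characteristic function of the set of $x\in L_q$ whose lower left entry lies in $\Xi_q$ modulo $q$. At all other places take $1_{L_v}$.

\begin{defn}
For $n>0$ and a function $\Phi$ on $X_Q$ put
$$Z_n=\sum_{[g]\in X_Q}\ \sum_{x\in V,\ N(x)=n}\varphi(g^{-1}xg)\,[g]\in\Z[X_Q],\qquad
\theta(\Phi,\varphi)=\sum_n\Phi(Z_n)e(n\tau),$$
where $e(z)=\exp(2\pi iz)$. We define $\theta(\Phi,\cdot)$ in the same way for other Schwartz functions.
\end{defn}

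If $N(x)=n$ and $H$ is the torus attached to $K=\Q(x)$ modulo the centre, then by the Skolem--Noether theorem
\begin{equation}\label{toric}
Z_n=\sum_{g\in H(\Q)\backslash G(\A_f)/\U_Q}\varphi(g^{-1}xg)\,[g].
\end{equation}
The weights in this sum are left invariant under $H(\A_f)$.

\begin{lem}\label{hecke}
For $t=T_v$, $U_q$, $\langle\delta\rangle$ we have $\theta(t\Phi,\varphi)=\theta(\Phi,\varphi')$, where $\varphi'$ is obtained by replacing the factor at $v$ or $q$ by, respectively,
$$1_{\Z_v}(Nx)\Big(\varphi_v(vx)+\Big(\frac{-Nx}{v}\Big)\varphi_v(x)+v\varphi_v(x/v)\Big),\qquad 1_{\Z_q}(Nx)\varphi_q(qx),\qquad\varphi_q(\delta x).$$
\end{lem}

\begin{proof}
We have $\varphi'(x)=\sum_h\varphi(h^{-1}xh)$, summed over the cosets in the inverse double coset. For $T_v$ this counts the neighbours of the standard lattice which are stable under $x$, and gives Eichler's formula above. The formula for $\langle\delta\rangle$ is clear. For $U_q$ we take $h=\left(\begin{smallmatrix}q&b\\0&1\end{smallmatrix}\right)$ with $b$ modulo $q$. If $x$ has first column $(x_1,x_3)$, then $h^{-1}xh$ has first column $(x_1-bx_3,qx_3)$. When $qx_3$ is a unit, $h^{-1}xh$ is integral for exactly one $b$ if $qx\in L_q$ and $Nx\in\Z_q$, and for no $b$ otherwise.
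\end{proof}

Let $\alpha_q\equiv2$ be the root in $\Z_p$ of $\alpha^2-a_q\alpha+q$. Define $f_Q:X_Q\to\Z/p^k$ by applying to $f$, for each $q\in Q$, the operator $\Phi\mapsto\Phi(\,\cdot\,\diag(1,q))-\alpha_q^{-1}\Phi$.

\begin{lem}\label{nonzero}
The function $f_Q$ factors through $M_Q$, and $f_Q(Z_{n_0})\in p^{c_3}(\Z/p^k)^*$.
\end{lem}

\begin{proof}
For $Q=\emptyset$ this is \eqref{heegner}, by \eqref{toric}. We add one prime $q$ at a time. The new function takes the value $f(v_1)-\alpha_q^{-1}f(v_0)$ on the edge $v_0\to v_1$ of the tree at $q$, so it has $U_q$-eigenvalue $\alpha_q$. The cosets at $q$ occurring in \eqref{toric} correspond bijectively to the edges with $v_0$ on the apartment of $H$ and $v_1$ off it. The two neighbours of $v_0$ on the apartment are translates of $v_0$ under $H(\Q_q)$. Hence the period is multiplied by
$$a_q-2-(q-1)/\alpha_q=(\alpha_q-1)^2/\alpha_q,$$
which is a unit.
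\end{proof}

\subsection{Theta series modulo $p$}
Let $\Theta$ be the space of all series $\sum_{x\in V}\phi(x)e(N(x)\tau)$, where $\phi=\varphi_\Sigma\otimes\phi'$ and $\phi'$ is any $\overline\Q$-valued Schwartz function on $V(\A_f^\Sigma)$. By weak approximation for $G$ it contains $\theta(\Phi,\varphi)$ for every $\overline\Q$-valued $\Phi$. If $n$ is an exponent occurring in $\Theta$, then $\Q(\sqrt{-n})$ is split at $S$ and inert at $\ell_0$.

For $v\notin\Sigma$ the metaplectic group $\Mp_2(\Q_v)$ acts on $\Theta$ through the Weil representation, and the actions at different places commute. We recall the formulas. The upper unipotent matrix $u(b)$ multiplies $\phi(x)$ by $\psi_v(bNx)$, where $\psi_v$ has kernel $\Z_v$. The Weyl element $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ acts by the Fourier transform; it conjugates the lower unipotent $\bar u(b)$ to $u(-b)$. A lift of $\diag(a,a^{-1})$ sends $\phi_v(x)$ to $\zeta|a|^{3/2}\phi_v(ax)$, where $\zeta^2$ is the Hilbert symbol $(a,-1)_v$. The group $\K_v=\SL_2(\Z_v)$ has a lift fixing $1_{L_v}$, and on this lift $\zeta=1$. Put $\K=\prod_{v\notin\Sigma}\K_v$.

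There is an integer $M_0$, supported on $\Sigma$ and depending only on $\varphi_\Sigma$, with the following property. For $h\in\Theta$ the square $h^2$ is a form of weight $3$ on $\Gamma(M_0M)$ for some $M$ prime to $\Sigma$, and
\begin{equation}\label{slash}
h^2|\gamma=(\gamma^{-1}h)^2\qquad(\gamma\in\Gamma(M_0)),
\end{equation}
where on the right $\gamma$ is viewed in $\K$. Put $C=[\SL_2(\Z):\Gamma(M_0)]/8$.

Fix a place of $\overline\Q$ above $p$. Let $\overline\Theta$ be the $\overline\F_p$-space of reductions of the members of $\Theta$ with integral coefficients. For non-zero $h\in\overline\Theta$ let $\ord h\ge0$ be its least exponent.

\begin{lem}\label{sturm}
The groups $\Mp_2(\Q_v)$, $v\notin\Sigma$, act on $\overline\Theta$. For every non-zero $h\in\overline\Theta$ the mean value of $\ord(\gamma h)$ over $\gamma\in\K$ is at most $C$.
\end{lem}

\begin{proof}
For the first claim we show that the least valuation of the coefficients is preserved. This is clear for $u(b)$. By \cite[VII, Corollaire 3.12]{DR} the least valuation of a form on $\Gamma(M_0M)$ is unchanged by a matrix congruent to $1$ modulo the $p$-part of the level. This valuation is additive in products, so \eqref{slash} proves the claim for $\K_v$. These elements and $\pm1$ generate $\Mp_2(\Q_v)$.

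Let $\tilde h\in\Theta$ lift $h$. The product of the $\tilde h^2|\gamma$ over the $m$ cosets of $\Gamma(M_0M)$ in $\Gamma(M_0)$ is a form of weight $3m$ on $\Gamma(M_0)$ with non-zero reduction. By Sturm's theorem \cite{Stu} the order of this reduction is at most $2mC$.
\end{proof}

\section{Fourier expansion}

\subsection{Counting non-zero coefficients}\label{count}

\begin{defn}
Let $\mathcal C$ be the space of $\K$-invariant $h=\sum c(n)e(n\tau)\in\overline\Theta$ for which there is an integer $M$ such that
\begin{equation}\label{eigen}
c(\ell^2n)+\Big(\frac{-n}{\ell}\Big)c(n)+\ell\,c(n/\ell^2)=a_\ell\,c(n)
\end{equation}
for all integers $n>0$ and all primes $\ell\equiv1\bmod M$.
\end{defn}

The exponents of such an $h$ are positive integers, and $\ord h\le C$ by Lemma \ref{sturm}. Hence $\mathcal C$ is finite-dimensional.

\begin{thm}\label{coeff}
Let $0\ne h=\sum c(n)e(n\tau)\in\mathcal C$. There is a set of primes $\ell$ of positive density for which the following hold.
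\begin{enumerate}
\item[(a)] There is an $m\le2C\ell$, prime to $\ell$, with $c(\ell m)\ne0$.
\item[(b)] There are at least $(\ell-1)/4$ integers $m\le4C\ell^2$, prime to $\ell$, with $c(\ell m)\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $h$ be the reduction of the theta series of $\phi$. Enlarge $M$ so that for all primes $\ell\equiv1\bmod M$ we have $\ell\equiv1\bmod p$ and $\left(\frac{-j}{\ell}\right)=1$ for $1\le j\le2C$, and also $\phi=1_{L_\ell}\otimes\phi^\ell$ with $\phi^\ell(\ell x)=\phi^\ell(x)$. Consider those $\ell\equiv 1\bmod M$ with $a_\ell\not\equiv2\bmod p$. They have positive density, because $\rb(G_{\Q(\zeta_M)})=\SL_2(\F_p)$.

Apply $\diag(\ell,\ell^{-1})$ to $1_{L_\ell}$ and average over $u(\ell\Z_\ell)$. Up to a unit we obtain the characteristic function of
$$\{x\in\ell^{-1}L_\ell:\ Nx\in\ell^{-1}\Z_\ell\}.$$
This function is invariant under translation by $L_\ell$. Its Fourier transform is therefore supported in $L_\ell$, so the function is fixed by $\bar u(\Z_\ell)$. It is also fixed by $u(\ell\Z_\ell)$ and by the diagonal matrices in $\K_\ell$. Thus
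$$h'=\sum_{m\ge1}c(\ell m)e(m\tau/\ell)-(a_\ell-1)h$$
lies in the $\Mp_2(\Q_\ell)$-span of $h$. It is fixed by $\K_v$ for $v\ne\ell$, and by the group $\bar I\subset\K_\ell$ of matrices which are lower triangular modulo $\ell$.

If $h'=0$, then $c(\ell^2n)=(a_\ell-1)c(n)$ for all $n$. Equation \eqref{eigen} at $\ell^2n$ then gives $(a_\ell-1)^2+1=a_\ell(a_\ell-1)$, that is, $a_\ell=2$ in $\F_p$. So $h'\ne0$. The function $\ord(\gamma h')$ is constant on $u(\Z_\ell)\bar I$, which has measure $\ell/(\ell+1)$ in $\K_\ell$. By Lemma \ref{sturm} we get $\ord h'\le2C$. The coefficients of $h'$ at integers $j\le2C$ vanish by \eqref{eigen}. This proves (a), by what is essentially the argument of \cite{KO}.

For $r\in\F_\ell^*$ put
$$h_r=\sum_{m\equiv r\bmod\ell}c(\ell m)e(m\tau/\ell).$$
This is an eigencomponent of $h'$ under $u(\Z_\ell)$. The kernel of $\K_\ell\to\SL_2(\F_\ell)$ is normal and fixes $h'$, so it fixes $h_r$. Moreover $\diag(a^{-1},a)h_r=h_{a^2r}$ for units $a$. By (a) we can choose $r$ with $h_r\ne0$. The upper triangular subgroup has index $\ell+1$ in $\SL_2(\F_\ell)$. By Lemma \ref{sturm} the mean of $\ord h_{r'}$ over the $(\ell-1)/2$ classes $r'\in r\F_\ell^{*2}$ is therefore at most $C(\ell+1)$. So at least half of these classes contain an $m\le2C\ell(\ell+1)$ with $c(\ell m)\ne0$.
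\end{proof}

\subsection{Relations between special divisors}\label{relations}
Let $q\notin\Sigma$ with $q\equiv1\bmod4p$, and let $I\subset\K_q$ be the group of matrices which are upper triangular modulo $q$. The second maximal compact subgroup containing $I$ is
$$\K'=\Big\{\begin{pmatrix}a&b/q\\qc&d\end{pmatrix}:\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(\Z_q)\Big\}.$$
It maps onto $\SL_2(\F_q)$, and $I$ is the inverse image of the lower triangular subgroup. The metaplectic cover splits over $\K'$ too, and the two splittings differ on $I$ by a character $\nu$ with $\nu^2=1$. Put $w'=\left(\begin{smallmatrix}0&1/q\\-q&0\end{smallmatrix}\right)\in\K'$ and
$$A_0=\sum_{b=0}^{q-1}u(b)w,\qquad A_1=\sum_{b=0}^{q-1}\bar u(qb)w'.$$

\begin{lem}\label{lower}
Let $0\ne h\in\overline\Theta$ be fixed by $I$, with $A_0A_1h=\beta h$ and $\beta=\pm2$. Then $h^*=(1+A_0)h$ is non-zero and fixed by $\K_q$. If $q\nmid n$ and the $n$-th coefficient of $h$ vanishes, then so does that of $h^*$.
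\end{lem}

\begin{proof}
The operator $1+A_0$ is the trace from $I$ to $\K_q$. On $I$-fixed vectors the Hecke relations for $\SL_2(\F_q)$ read
$$A_0^2=q+(q-1)A_0,\qquad A_1^2=\nu(-1)q+\Big(\sum_{a\in\F_q^*}\nu(a)\Big)A_1.$$
Since $q\equiv1\bmod4p$ they become $A_0^2=A_1^2=1$. Hence $A_1h=\beta A_0h$. If $h^*=0$, then $A_1h=-\beta h$, so that $\beta^2=1$. This is false for $p\geq5$.

We have $\K'=u(q^{-1}\Z_q)I\cup w'I$, so the $\K'$-span of $h$ is spanned by the $u(b/q)h$ and by $w'h$. The latter is fixed by $u(q^{-1}\Z_q)$, so its $n$-th coefficient vanishes. If the $n$-th coefficient of $h$ vanishes, the same is therefore true of $A_1h$, of $A_0h$ and of $h^*$.
\end{proof}

Call a finite set $D$ of positive integers \emph{separating} if no non-zero member of $\mathcal C$ has $c(n)=0$ for all $n\in D$.

\begin{prop}\label{generate}
Let $D$ be separating, and let $Q$ be a Taylor--Wiles set of primes not dividing any member of $D$. Then $Z_{n_0}\in\sum_{n\in D}\T_\m Z_n$ in $M_Q$.
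\end{prop}

\begin{proof}
Let $\mathcal P\subset\Z[X_Q]$ be the $\T$-span of all the $Z_n$. If the statement fails, Nakayama's lemma gives a non-zero homomorphism $\mathcal P/\m\mathcal P\to\F_p$ which kills $Z_n$ for $n\in D$. Lift it to a homomorphism $\mathcal P\to\Z$, and extend this to a function $\Phi:X_Q\to\Q$. Although $\Phi$ may have denominators, $\theta(t\Phi,\varphi)$ is integral for all $t\in\T$, and reduces to zero for $t\in\m$. The reduction $h$ of $\theta(\Phi,\varphi)$ is non-zero, and its coefficients at $D$ vanish.

Let $q\in Q$. The function $\varphi_q$ is fixed by $u(\Z_q)$. It is invariant under translation by the $x\in L_q$ whose lower left entry is divisible by $q$. On the dual of this lattice $N$ takes values in $q^{-1}\Z_q$, so $\varphi_q$ is fixed by $\bar u(q\Z_q)$. By Lemma \ref{hecke} the diagonal matrices of $\K_q$ act on $\theta(\Phi,\varphi)$ as the $\langle\delta\rangle$ act on $\Phi$. Hence $h$ is fixed by $I$.

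Next, $A_0A_1=\sum_{b\bmod q^2}u(b)ww'$, and $ww'$ lifts $\diag(-q,-1/q)$. As $\varphi_q$ is even and $-1$ is a square in $\Q_q$,
$$A_0A_1\varphi_q(x)=\pm q^{1/2}\,1_{\Z_q}(Nx)\,\varphi_q(qx).$$
Since $q^{1/2}\equiv\pm1$ and $U_q-2\in\m$, Lemma \ref{hecke} gives $A_0A_1h=\pm2h$.

Now apply Lemma \ref{lower} at each $q\in Q$ in turn. We obtain a non-zero $\K$-invariant $h^*$ whose coefficients at $D$ vanish. It is the reduction of $\theta(\Phi,\varphi^*)$, where $\varphi^*$ differs from $\varphi$ only at $Q$. By Lemma \ref{sturm}, $\theta((T_\ell-a_\ell)\Phi,\varphi^*)$ still reduces to zero for $\ell\notin\Sigma\cup Q$. For $\ell\equiv1$ modulo a suitable integer, the factors of $\varphi^*$ away from $\ell$ are invariant under $x\mapsto\ell x$, and Lemma \ref{hecke} gives \eqref{eigen}. So $h^*\in\mathcal C$, which contradicts the choice of $D$.
\end{proof}

\section{Deformations}\label{deform}

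\subsection{Taylor--Wiles families}
For $v\in S$ put $\rho_v=\rho_E|_{G_{\Q_v}}$. Let $\rho_{\ell_0}$ be an unramified representation over $\Z_p$ with Frobenius eigenvalues $\epsilon,\epsilon\ell_0$ which is congruent to $\rho_E$ modulo $p^k$.

\begin{defn}
A \emph{rigid lift} of level $Q$ over $B$ is a lift $\rho$, unramified outside $\Sigma\cup Q$, together with isomorphisms $\rho|_{G_{\Q_v}}\cong\rho_v\otimes B$ lifting the identity, for $v\in\Sigma$. We consider these up to strict equivalence.
\end{defn}

\begin{prop}\label{family}
Suppose that for some $r$ and every $m\geq1$ we are given a Taylor--Wiles set $Q_m$ of $r$ primes congruent to $1$ modulo $p^m$, such that no non-zero class in $H^1(\Q,\ad(1))$ is unramified outside $\Sigma$ and trivial at $Q_m$. Then for some $Q=Q_m$ and some $g$ the ring
$$A=\Z_p[[x_1,\dots,x_g]]/(p,x_1,\dots,x_g)^k$$
has the following properties.
\begin{enumerate}
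\item[(a)] It carries a rigid lift $\rho_A$ of level $Q$ which is universal for coefficient rings with $\m_B^k=0$.
\item[(b)] There is a homomorphism $F:M_Q\to A$ with $F\equiv p^{c_1}f_Q$ modulo $(x_1,\dots,x_g)$, such that $F\circ T_v=\tr\rho_A(\Fr_v)F$ for $v\notin\Sigma\cup Q$ and $F(\T_\m Z)\subset A\,F(Z)$ for all $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R_{\ell_0}$ classify framed deformations at $\ell_0$ of the shape $\left(\begin{smallmatrix}\eta\kappa&*\\0&\eta\end{smallmatrix}\right)$, with $\eta$ unramified and $\eta(\Fr_{\ell_0})=\epsilon$. Since $\ell_0\not\equiv\pm1\bmod p$, all eigenforms occurring in $M_Q$ have this shape, and $R_{\ell_0}$ is a power series ring in three variables $\underline t_{\ell_0}$. We choose these to vanish at $\rho_{\ell_0}$. Put $R_\Sigma=\hat\otimes_{v\in\Sigma}R_v$. Let $\lambda:R_\Sigma\to\Z_p$ be the point $(\rho_v)$, let $\underline t$ be the union of the $\underline t_v$, and put $e=\otimes_{v\in S}e_v$.

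Let $R_Q^\square$ classify deformations of $\rb$ with determinant $\kappa$ which are unramified outside $\Sigma\cup Q$, framed at $\Sigma$, and of the types $R_v$ there. Let $R_Q$ be its unframed version. By local--global compatibility $\T_\m$ is a quotient of $R_Q$. Put $M_Q^\square=M_Q\otimes_{R_Q}R_Q^\square$. The ring $R_Q$ is generated by traces of Frobenius elements \cite{Car}. So $f_Q$ extends to a map $M_Q^\square\to\Z/p^k$ which is linear for the point of $R_Q^\square$ given by $E[p^k]$.

By our hypothesis and the Greenberg--Wiles formula, $R_{Q_m}^\square$ is a quotient of $R_\infty=R_\Sigma[[x_1,\dots,x_g]]$ with $g=r+|\Sigma|-2$. We choose the images of the $x_i$ to vanish at the point $E[p^k]$. Note that $\dim R_\infty=r+4|\Sigma|$. The module $M_{Q_m}$ is free of constant rank over the group ring of $\prod_{q\in Q_m}\F_q^*/\Xi_q$. The patching construction (\cite{TW}, \cite{Dia}, in the form of \cite[\S2.2]{K2}) therefore gives a finite $R_\infty$-module $M_\infty$ with two properties. It is finite free over a power series ring over $\Z_p$ in $r+4|\Sigma|-1$ variables which acts through $R_\infty$, so it is maximal Cohen--Macaulay. For every open ideal $\mathfrak c$ there is a $Q=Q_m$ with $M_\infty/\mathfrak c\cong M_Q^\square/\mathfrak c$ as $R_\infty$-modules.

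By Lemma \ref{slice}, $(\underline t,p,\underline x)$ is a system of parameters. Hence $M_\infty/(\underline t)$ is finite free over $\Z_p[[\underline x]]$. Take $\mathfrak c=(\underline t)+(p,\underline x)^{2k}$. Then $M_Q^\square/\mathfrak c$ is free over $A'=\Z_p[[\underline x]]/(p,\underline x)^{2k}$, so $f_Q$ lifts to an $A'$-linear map $F_0:M_Q^\square/\mathfrak c\to A'$. The map $F'=F_0\circ e$ lifts $p^{c_1}f_Q$. Since $e$ is killed by $\ker\lambda$, it is linear for the homomorphism $R_\infty\to A'$ extending $\lambda$.

The kernel of $R_\infty\to R_Q^\square$ annihilates $F'(Z_{n_0})$, which by Lemma \ref{nonzero} does not lie in $(p,\underline x)^k$. The graded ring of $\Z_p[[\underline x]]$ is a domain, so this kernel maps to zero in $A$. Thus $A$ is the quotient of $R_Q^\square\otimes_{R_\Sigma,\lambda}\Z_p$ by the $k$-th power of its maximal ideal. This is (a), and the reduction $F$ of $F'$ satisfies (b).
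\end{proof}

\subsection{Lifting Selmer classes}
Call $K=\Q(\sqrt{-n})$ \emph{exceptional} if it is split at $S$, inert at $\ell_0$, and $\dim\Sel_p(E_{-n})\ge2$.

\begin{lem}\label{class}
If $K$ is exceptional, there is a non-zero $\bar s_K\in H^1(\Q,\rb\chi_K)$ which is unramified outside $\Sigma$, trivial at $\ell_0$, and at each $v\in S$ is the reduction of a torsion class $s_{K,v}\in H^1(\Q_v,\rho_v)$.
\end{lem}

\begin{proof}
We look for $\bar s_K$ in $\Sel_p(E_{-n})$. At primes ramified in $K$ the local cohomology vanishes. The $p$-adic completion of $E(\Q_v)$ is finite for $v\ne p$ and has rank one for $v=p$, so the requirement at $S$ imposes at most one linear condition. The eigenvalues of $\Fr_{\ell_0}$ on $\rb\chi_K$ are $-\epsilon,-2\epsilon$. If $\epsilon=1$, then $H^1_{\rm ur}(\Q_{\ell_0},\rb\chi_K)=0$ and there is no further condition. If $\epsilon=-1$ there is at most one, and $\dim\Sel_p(E_{-n})\ge3$ by \eqref{parity}.
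\end{proof}

Fix these classes, and put $s_{K,\ell_0}=0$. Let $\rho$ be a rigid lift over $B$. We call $s\in H^1(\Q,\rho\chi_K)$ \emph{admissible} if it reduces to $\bar s_K$, equals $s_{K,v}\otimes1$ at each $v\in\Sigma$, and is unramified elsewhere. Note that $H^1(\Q_v,\rho\chi_K)=0$ if $v\in Q$ or if $v$ ramifies in $K$.

Let $\mathcal F$ be a finite set of exceptional fields, and choose cocycles for the $\bar s_K$. Put $W=\bigoplus_{K\in\mathcal F}\rb\chi_K$. Let $\g$ be the space of pairs $(\xi,(w_K))\in\ad\times W$, on which $G_\Q$ acts by conjugating $\left(\begin{smallmatrix}\xi&w_K\\0&0\end{smallmatrix}\right)$ by $\left(\begin{smallmatrix}\rb\chi_K&\bar s_K\\0&1\end{smallmatrix}\right)$. Write $\g^*$ for its Cartier dual. Using the Weil pairing we have exact sequences
$$0\to W\to\g\to\ad\to0,\qquad0\to\ad(1)\to\g^*\to W\to0.$$

\begin{lem}\label{primes}
There are sets $Q_m$ as in Proposition \ref{family}, avoiding any given finite set of primes, with the following property. Let $y=(y_{K,v})\in\bigoplus_vH^1(\Q_v,W)$ satisfy
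\begin{equation}\label{orth}
\sum_v{\rm inv}_v(y_{K,v}\cup\bar s_K)=0\qquad\text{for all }K\in\mathcal F.
\end{equation}
Then there is $\zeta\in H^1(\Q,\g)$ such that $\zeta_v-y_v\in H^1(\Q_v,\g)$ is zero for $v\in\Sigma$ and unramified for $v\notin\Sigma\cup Q_m$.
\end{lem}

\begin{proof}
Let $\mathcal H\subset H^1(\Q,\g^*)$ be the finite group of classes unramified outside $\Sigma$. By Poitou--Tate duality the property holds if every class in $\mathcal H$ which is trivial at $Q_m$ maps into $\bigoplus_K\F_p\bar s_K\subset H^1(\Q,W)$.

Let $M$ be the compositum of $\Q(\zeta_{4p^m})$, $K_0$ and the $K\in\mathcal F$. Put $L_0=M(E[p])$, and let $L/L_0$ be cut out by the $\bar s_K$. An element of $\Gal(L_0/\Q)$ on which $\rb$ is the scalar $2$ is central. It acts by $4$ on $\ad(1)$ and by $\pm2$ on $\rb\chi_K$, so $\Gal(L_0/\Q)$ has no cohomology in these modules. The $\rb\chi_K$ are absolutely irreducible and pairwise non-isomorphic. It follows that $\Gal(L/L_0)\cong W$ and that
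$$H^1(L/\Q,\ad(1))=0,\qquad H^1(L/\Q,W)=\bigoplus_K\F_p\bar s_K.$$
For the stated property and for the hypothesis of Proposition \ref{family} it is therefore enough that every $t\in\mathcal H$ which is trivial at $Q_m$ vanishes on $G_L$.

Suppose $t(G_L)\ne0$. We claim that this submodule of $\g^*$ contains $\ad(1)$. By irreducibility it suffices that it meets $\ad(1)$. If it contains a functional $\omega$ which is non-zero on $W\subset\g$, then for $\sigma\in G_{L_0}$ the element $(\sigma-1)\omega\in\ad(1)$ is the functional $\xi\mapsto\omega((\xi\bar s_K(\sigma))_K)$. This is non-zero for some $\sigma$, because $\Gal(L/L_0)=W=\ad\cdot W$. The claim follows.

Choose $\sigma\in G_M$ with $\rb(\sigma)=\diag(2,1/2)$, of order prime to $p$ on $L$. It acts semisimply on $\g^*$ and fixes a non-zero vector of $\ad(1)$. After multiplying $\sigma$ by an element of $G_L$ we thus have $t(\sigma)\notin(\sigma-1)\g^*$. Chebotarev's theorem gives infinitely many Taylor--Wiles primes $q\equiv1\bmod p^m$ at which $t$ is non-trivial. After at most $r=\dim\mathcal H$ such steps we are done, and we add further primes so that $|Q_m|=r$.
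\end{proof}

Let $Q$, $A$ and $F$ be given by Proposition \ref{family} for these sets $Q_m$. In the next proof we correct lifts by global cocycles, following Ramakrishna \cite{Ram}.

\begin{prop}\label{loci}
There are a presentation $A=\Z_p[[x'_1,\dots,x'_g]]/(p,\underline x')^k$ and pairwise disjoint subsets $I_K\subset\{1,\dots,g\}$, for $K\in\mathcal F$, such that $\bar s_K$ has an admissible lift over $A/(x_i':i\in I_K)$.
\end{prop}

\begin{proof}
Let $B'\to B$ be a surjection of coefficient rings with kernel $\F_p\iota$, and assume $\m_{B'}^k=0$. Let $\rho'$ be a rigid lift over $B'$, and let $s$ be an admissible lift of $\bar s_K$ over $B$. At each $v$ the class $s$ has a lift $s'_v$ of the required kind: $s_{K,v}\otimes1$ for $v\in\Sigma$, and an unramified class otherwise. The obstruction to lifting $s$ globally is thus a locally trivial class in $H^2(\Q,\rb\chi_K)$, hence zero. Choose a lift $s'\in H^1(\Q,\rho'\chi_K)$, and write
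$${\rm loc}_v\,s'=s'_v+\iota y_{K,v},\qquad y_{K,v}\in H^1(\Q_v,\rb\chi_K),$$
with almost all $y_{K,v}$ zero.

The determinant makes the cup product on $H^1(\Q_v,\rho'\chi_K)$ a symmetric pairing with values in $B'$. We have $s'_v\cup s'_v=0$ for all $v$. For $v\in\Sigma$ the reason is that $s_{K,v}\cup s_{K,v}$ is a torsion element of $\Z_p$. So global reciprocity gives
$$0=\sum_v{\rm inv}_v(s'\cup s')=2\iota\sum_v{\rm inv}_v(y_{K,v}\cup\bar s_K),$$
which is \eqref{orth} for $K$.

Let $\zeta=(\xi,(w_K))$ be a cocycle given by Lemma \ref{primes}, for any $y$ satisfying \eqref{orth} and having this $K$-component. Make the replacement
\begin{equation}\label{correct}
\begin{pmatrix}\rho'\chi_K&s'\\0&1\end{pmatrix}\longmapsto
\Big(1-\iota\begin{pmatrix}\xi&w_K\\0&0\end{pmatrix}\Big)\begin{pmatrix}\rho'\chi_K&s'\\0&1\end{pmatrix}.
\end{equation}
At $v\in\Sigma$ the cocycle $\zeta-y_v$ is the coboundary of an element of $\g$. We change the rigidification at $v$ by the $\ad$-component of this element. The result is a rigid lift together with an admissible class, and nothing has changed modulo $\iota$. Rigid lifts themselves lift from $B$ to $B'$ by Proposition \ref{family}(a). Hence \emph{a rigid lift with an admissible class over $B$ always lifts to such a pair over $B'$.}

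Let $\mathfrak t$ be the tangent space of $A/p$, that is, the space of rigid lifts over the dual numbers. Let $\mathfrak t_K$ be the subspace over which $\bar s_K$ has an admissible lift. Given $\xi_K\in\mathfrak t$ for every $K\in\mathcal F$, form $y_K$ as above with $B=\F_p$ and $\rho'=\xi_K$. Choose a single $\zeta$ for $y=(y_K)_K$. Its $\ad$-component, with the changes of rigidification, is an element $\xi\in\mathfrak t$. By \eqref{correct} we have $\xi_K-\xi\in\mathfrak t_K$ for every $K$. Thus $\mathfrak t\to\bigoplus_K\mathfrak t/\mathfrak t_K$ is onto. After a linear change of coordinates, $\mathfrak t_K$ is therefore defined by the vanishing of the $x_i$ with $i\in I_K$, for disjoint sets $I_K$.

Put $A_K=\Z_p[[x_i:i\notin I_K]]/(p,\underline x)^k$. The ring $A_K/(p,\m_{A_K}^2)$ is a fibre product of copies of the dual numbers, so the rigid lift induced on it by $\rho_A$ carries an admissible class. Lift this pair step by step to $A_K$. We get a homomorphism $A\to A_K$ which agrees with the obvious one modulo $(p,\m_{A_K}^2)$. It is onto, and its kernel is generated by elements $x_i'\equiv x_i\bmod(p,\m_A^2)$, for $i\in I_K$. Put $x'_i=x_i$ for $i$ outside all the $I_K$. Then the $x_i'$ are again coordinates on $A$.
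\end{proof}

\section{Arithmetic properties}

\subsection{A reciprocity law}\label{reciprocity}
We now adapt the first reciprocity law of \cite{BD} to eigenforms with values in a coefficient ring. No multiplicity one statement is required.

\begin{prop}\label{recip}
Let $\rho$ be a rigid lift of level $Q$ over $B$, and let $F:\Z[X_Q]\to B$ satisfy $F\circ T_v=\tr\rho(\Fr_v)F$ for $v\notin\Sigma\cup Q$. Suppose that $K=\Q(\sqrt{-n})$ is exceptional and that $\bar s_K$ has an admissible lift $s$ over $B$. Then $p^{c_2}F(Z_n)=0$.
\end{prop}

\begin{proof}
Choose $\ell\nmid n$ outside $\Sigma\cup Q$ by Lemma \ref{cheb}, with $\chi=\chi_K$. Then $\rho(\Fr_\ell)$ has eigenvalues $-1,-\ell$. Let $Y/\Q$ be the Shimura curve for the adjoint group of the quaternion algebra of discriminant $\ell_0\ell$, with level $\U_Q$ away from $\ell$ and the units of the maximal order at $\ell$. Put $J={\rm Pic}^0(Y)$.

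We use the following consequences of the \v Cerednik--Drinfeld theorem (see \cite[\S5]{BD} and \cite[\S1]{Nek}). Over $K_\ell$ the curve $Y$ has a regular semistable model, and $J$ has split toric reduction. The dual graph has vertex set $X_Q\times\Z/2$, and the neighbours of $(x,i)$ are the $(x',i+1)$ with $x'$ in $T_\ell x$. The component group $\Psi$ of $J$ is the group of divisors on the graph of degree zero on each connected component, modulo the image of the Laplacian. Finally, with $H$ as in \eqref{toric}, there is a family of CM points indexed by $H(\Q)\backslash G(\A_f^\ell)/\U_Q^\ell$, on which $G_K$ acts through $H(\A_f^\ell)$. The point $g$ specializes to $([gg_\ell],0)$, where $g_\ell$ is the unique vertex fixed by $H(\Q_\ell)$.

By \eqref{toric}, $Z_n\times\{0\}$ is therefore the specialization of a divisor $Z'$ defined over $K$. Choose a prime $v$, congruent to $1$ modulo a large integer so that $T_v$ preserves the geometric components of $Y$, with $a_v\not\equiv v+1\bmod p$. Put $P=(T_v-v-1)Z'\in J(K)$. Since $F\circ T_\ell=-(\ell+1)F$, the function $(x,i)\mapsto(-1)^iF(x)$ induces a Hecke-equivariant map $\tilde F:\Psi\to B$. The value $\tilde F(P)$ is a unit multiple of $F(Z_n)$.

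Localize at the ideal $\m'$ generated by $p$ and the $T_v-a_v$ for $v\notin\Sigma\cup Q\cup\{\ell\}$. Let $\mathcal V=(T_pJ)_{\m'}$, and let $\T'$ be the algebra generated by these $T_v$ on $\mathcal V$. The reduction of the identity component of $J$ has order a power of $\ell^2-1$, which is prime to $p$. So Kummer theory gives
$$\Psi_{\m'}\cong(J(K_\ell)\hat\otimes\Z_p)_{\m'}\cong H^1(K_\ell,\mathcal V).$$
If $\mathcal V=0$ we are done. Otherwise there is a lift $\rho':G_\Q\to\GL_2(\T')$ of $\rb$ with $\tr\rho'(\Fr_v)=T_v$ \cite{Car}. As $\mathcal V\otimes\overline\Q_p$ is a sum of specializations of $\rho'$, the algebra $\T'[G_\Q]$ acts on $\mathcal V$ through $M_2(\T')$. Hence $\mathcal V=\rho'\otimes_{\T'}\mathcal N$ for a $\T'$-module $\mathcal N$.

In a suitable basis of $\rho'$ a Frobenius element at $\ell$ acts by $\diag(-\ell,-1)$, and a generator $\sigma$ of tame inertia acts by $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$. Here $a$ is not a zero divisor, since the reduction is toric. As $\ell^2\not\equiv1\bmod p$, inflation--restriction shows that the first coordinate of the value of a cocycle at $\sigma$ gives an isomorphism $H^1(K_\ell,\mathcal V)\cong\mathcal N/a\mathcal N$. We may thus view $\tilde F$ as a Hecke-equivariant map $\mathcal N\to B$.

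Let $\mathfrak b$ be the ideal generated by its image. Then $\T'$ maps to $B/{\rm Ann}\,\mathfrak b$. Over this ring $\rho'$ and $\rho$ have the same trace, so they are isomorphic \cite{Car}. We obtain a $G_\Q$-equivariant map
$$1\otimes\tilde F:\mathcal V\to\rho\otimes_B\mathfrak b\subset\rho.$$
Let $z\in H^1(K,\rho)$ be the image of the Kummer class of $P$. It is unramified outside $\Sigma\cup Q\cup\{\ell\}$, and $z(\sigma)$ is $\tilde F(P)$ times a generator of the $(-\ell)$-eigenline of $\rho(\Fr_\ell)$.

Now consider the identity $\sum_w{\rm inv}_w(z\cup s)=0$ over $K$. The term at $\ell$ is a unit multiple of $\tilde F(P)$, because $s$ generates the unramified cohomology. The terms above $S$ are killed by $p^{c_2}$, because the local classes of $s$ are. At every other place either $s$ is trivial or both classes are unramified. Hence $p^{c_2}\tilde F(P)=0$.
\end{proof}

\subsection{Selmer groups of quadratic twists}

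\begin{thm}\label{form}
There is a non-zero $h=\sum c(n)e(n\tau)\in\mathcal C$ such that only finitely many of the fields $\Q(\sqrt{-n})$ with $c(n)\ne0$ are exceptional.
\end{thm}

\begin{proof}
Suppose not. Then the functionals $c(n)$ with $\Q(\sqrt{-n})$ exceptional have no common kernel on $\mathcal C$, and this remains true after finitely many fields are discarded. Since $\mathcal C$ is finite-dimensional, we can choose separating sets $D_1,\dots,D_k$ such that the sets $\mathcal F_j=\{\Q(\sqrt{-n}):n\in D_j\}$ are pairwise disjoint and consist of exceptional fields.

Apply Lemma \ref{primes} to $\mathcal F=\bigcup\mathcal F_j$, avoiding the primes which divide a member of some $D_j$. Let $Q$, $A$, $F$, $x_i'$ and $I_K$ be given by Propositions \ref{family} and \ref{loci}, and put $I_j=\bigcup_{K\in\mathcal F_j}I_K$. By Proposition \ref{recip} we have $p^{c_2}F(Z_n)\in(x_i':i\in I_j)$ for $n\in D_j$. By Proposition \ref{generate} it follows that
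$$p^{c_2}F(Z_{n_0})\in\bigcap_{j=1}^k\,(x'_i:i\in I_j).$$
The $k$ sets $I_j$ are disjoint, so a monomial of degree less than $k$ misses one of them. The intersection is therefore zero in $A$. Reducing modulo the original variables $x_1,\dots,x_g$ we find that $p^{c_1+c_2}f_Q(Z_{n_0})=0$ in $\Z/p^k$. This contradicts Lemma \ref{nonzero}, since $k>c_1+c_2+c_3$.
\end{proof}

We now drop the assumption on the analytic rank of $E$.

\begin{thm}\label{main}
Let $E/\Q$ be an elliptic curve and $p\ge5$ a prime such that $G_\Q\to{\rm Aut}(E[p])$ is surjective. Let $S$ be a finite set of primes containing those dividing $2pN_E$, and let $d_0\neq0$ be an integer. Let $\mathcal D$ be the set of non-zero integers $d$ such that $d/d_0$ is a square in $\Q_v$ for all $v\in S\cup\{\infty\}$ and
$$\dim\Sel_p(E_d)=\frac{1-w(E_{d_0})}{2}.$$
Let $\mathcal A(X)$ be the number of squarefree $d\in\mathcal D$ with $|d|\le X$. Then there is a constant $c>0$ such that the following hold.
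\begin{enumerate}
\item[(a)] For all large $X$ we have $\#\{d\in\mathcal D:|d|\le X\}\ge cX^{2/3}/\log X$.
\item[(b)] For all large $Y$ there is an $X\in[Y,Y^4]$ with $\mathcal A(X)\ge cX^{2/3}/\log X$.
\item[(c)] For all large $X$ we have $\mathcal A(X)\ge cX^{1/2}/\log X$.
\end{enumerate}
\end{thm}

\begin{proof}
The local conditions imply $w(E_d)=w(E_{d_0})$. By \eqref{parity} the condition on the Selmer group therefore just says that its dimension is at most one.

By \cite{FH} there is an integer $\Delta$ such that $\Delta/d_0$ is negative and a square in $\Q_v$ for all $v\in S$, and $E_\Delta$ has analytic rank at most one. We apply the previous sections to $E_\Delta$, adding the primes dividing $\Delta$ to $S$. Let $h$ be given by Theorem \ref{form}. If $c(n)\ne0$ and a sufficiently large prime divides $n$ exactly once, then $\Q(\sqrt{-n})$ is not exceptional, and so $d=-\Delta n\in\mathcal D$.

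For large $Y$ there are $\gg Y/\log Y$ primes $\ell\in[Y,2Y]$ as in Theorem \ref{coeff}. By part (b) of that theorem each gives $\gg Y$ integers $d\in\mathcal D$ which are exactly divisible by $\ell$ and satisfy $|d|\le C'Y^3$, for a constant $C'$. An integer of this size has at most three prime factors in $[Y,2Y]$. So we obtain $\gg Y^2/\log Y$ distinct integers, which proves (a).

The squarefree parts $d'$ of these integers lie in $\mathcal D$ and satisfy $Y\le|d'|\le C'Y^3$. Hence
$$\frac{Y^2}{\log Y}\ll\sum_{d'}\Big(\frac{C'Y^3}{|d'|}\Big)^{1/2}.$$
If $\mathcal A(X)\le cX^{2/3}/\log X$ throughout $[Y,C'Y^3]$, partial summation bounds the right side by $O(cY^2/\log Y)$. This is impossible for small $c$, which proves (b).

Finally, Theorem \ref{coeff}(a) gives for each of our primes $\ell$ a squarefree $d\in\mathcal D$ which is divisible by $\ell$ and satisfies $|d|\ll Y^2$. Each such $d$ arises from at most two primes $\ell$. This proves (c).
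\end{proof}

Both root numbers occur, since changing the sign of $d_0$ while keeping its square classes at $S$ changes $w(E_{d_0})$. We also obtain a result on $L$-values in the semistable case considered in \cite{Pra}.

\begin{cor}
Assume in addition that $E$ is semistable and has good ordinary reduction at $p$. Then the three bounds of Theorem \ref{main} hold for the set of $d$ such that $L(E_d,1)/\Omega_{E_d}$ is a $p$-adic unit.
\end{cor}

\begin{proof}
Choose $d_0$ such that $\Q(\sqrt{d_0})$ is unramified at $S$, the twist $E_{d_0}$ has non-split reduction at all primes dividing $N_E$, and $w(E_{d_0})=1$. For $d\in\mathcal D$ the curve $E_d$ is ordinary at $p$, its Tamagawa numbers are at most $4$, and $\Sel_p(E_d)=0$. By \cite{Rib} the representation $E_d[p]$ is ramified at some prime of multiplicative reduction. Under these hypotheses \cite[Theorem 2]{SU} shows that $L(E_d,1)\ne0$ and that the $p$-part of the Birch--Swinnerton-Dyer formula holds.
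\end{proof}

\begin{rem}
The full Birch--Swinnerton-Dyer formula for curves of Selmer corank at most one has been announced in \cite{OA2}. Granting it, every $E_d$ with $d\in\mathcal D$ in Theorem \ref{main} has algebraic and analytic rank $(1-w(E_d))/2$, and the analytic order of its Tate--Shafarevich group is prime to $p$. Our proofs use neither \cite{OA1} nor \cite{OA2}.
\end{rem}

\end{document}
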